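# Ladyzhenskaya's uniqueness exponent for power-law fluids is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ladyzhenskaya proved that energy solutions of the forced three-dimensional power-law fluid equations exist for $p\ge 11/5$, and that they are unique for $p\ge 5/2$ if the viscosity is bounded below. We show that her uniqueness theorem is optimal. In every dimension $d\ge3$ and for every $p>2d/(d+2)$, Leray–Hopf solutions are unique for all data in the energy class if and only if $p\ge(d+2)/2$ and the viscosity is bounded below. In particular, uniqueness fails in three dimensions for $11/5\le p<5/2$, where the problem is critical or subcritical and every solution satisfies the energy equality. The main new ingredient is geometric: any two incompressible flows can be uniformly approximated by flows whose strain rates are of comparable size and have almost disjoint supports.

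## 1. Introduction

### 1.1 The problem

Let $d\ge3$. Let $\Omega$ be a bounded open subset of $\mathbb R^d$, with the no-slip condition, or the torus, with mean-zero fields. On $(0,T_*)\times\Omega$ we consider
$$
\partial_tu+\operatorname{div}(u\otimes u)-\operatorname{div}S(Du)+\nabla\pi=f,\qquad \operatorname{div}u=0,\qquad u(0)=u_0. \tag{1}
$$
Here $Du$ is the symmetric gradient and $S(A)=\mu(|A|)A$, with $S(0)=0$. We assume that $\mu\in C^1(0,\infty)$ and that, for some $p>1$ and $\delta\ge0$,
$$
\mu(s)\asymp(\delta+s)^{p-2},\qquad \kappa(s):=\frac{s\mu'(s)}{\mu(s)}\ \text{ extends to a continuous map }[0,\infty]\to(-1,\infty).
$$
This covers the usual viscosities $(\nu_0+\nu_1s)^{p-2}$, $(\nu_0+\nu_1s^2)^{(p-2)/2}$ and, for $p\ge2$, $\nu_0+\nu_1s^{p-2}$, where $\nu_0\ge0$ and $\nu_1>0$. With $\hat A=A/|A|$ we have $S'(A)=\mu(|A|)\big(I+\kappa(|A|)\hat A\otimes\hat A\big)$. Integration along segments gives the standard relations
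$$
\big(S(A+G)-S(A)\big):G\asymp|S(A+G)-S(A)|\,|G|\asymp(\delta+|A|+|G|)^{p-2}|G|^2. \tag{2}
$$

Let $L^2_\sigma$ and $\mathcal V_p$ be the closures of the solenoidal test fields in $L^2$ and $W^{1,p}$. We write $\|\cdot\|$ for the spatial $L^2$ norm. The natural data are
$$
u_0\in L^2_\sigma,\qquad f\in L^{p'}(0,T_*;\mathcal V_p'). \tag{3}
$$
A *Leray–Hopf solution* is a weak solution $u\in C_w([0,T_*];L^2_\sigma)\cap L^p(0,T_*;\mathcal V_p)$ such that
$$
\tfrac12\|u(t)\|^2+\int_s^t\!\!\int S(Du):Du\le\tfrac12\|u(s)\|^2+\int_s^t\langle f,u\rangle \tag{4}
$$
for $s=0$ and almost every $s>0$, and for all $t\ge s$.

### 1.2 Previous results

Three exponents organize the theory: $\frac{2d}{d+2}<\frac{3d+2}{d+2}<\frac{d+2}2$. For $d=3$ they are $6/5$, $11/5$ and $5/2$.

**Existence.** For $p\ge\frac{3d+2}{d+2}$, the scaling-critical exponent, existence goes back to Ladyzhenskaya [La] and Lions [Li]; see also [MNRR]. In this range every weak solution in the energy class is continuous in $L^2$ and satisfies (4) with equality. Diening, Růžička and Wolf [DRW] extended existence to $p>\frac{2d}{d+2}$.

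**Uniqueness.** For $\delta>0$ and $p\ge\frac{d+2}2$, uniqueness is classical [La, Li]. For $d=3$, $\delta>0$ and $11/5\le p<5/2$, Bulíček, Kaplický and Pražák [BKP] proved uniqueness when $u_0\in\mathcal V_p$ and $f$ lies in the Nikolskii space $N^{\sigma,p'}(0,T_*;\mathcal V_p')$ for some
$$
\sigma>\sigma_*:=(p-1)\Big(\frac5{2p}-1\Big).
$$
The condition on $f$ means that $\|f(\cdot+h)-f\|_{L^{p'}\mathcal V_p'}\le Ch^\sigma$. They record uniqueness for the data (3) in this range as open, and call it the "existence-uniqueness gap".

**Non-uniqueness.** Burczak, Modena and Székelyhidi [BMS] constructed non-unique unforced Leray–Hopf solutions for $p<\frac{2d}{d+2}$. They also constructed non-unique distributional solutions, not of Leray–Hopf class, for $p<\frac{3d+2}{d+2}$. Berkemeier [Be] obtained non-unique ergodic Leray–Hopf solutions with additive noise, again for $p<\frac{2d}{d+2}$.

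Above $\frac{2d}{d+2}$, Leray–Hopf non-uniqueness was, to my knowledge, known only for the Navier–Stokes equations. It is due to Albritton, Brué and Colombo [ABC] with a force in $L^1L^2$; see [HWY, HQSZ] for the unforced problem. The extension to fractional dissipation [KMS] reaches the scaling-critical exponent from below.

### 1.3 Results

**Theorem 1.** *Let $d\ge3$ and $p>\frac{2d}{d+2}$. Leray–Hopf solutions of (1) are unique for all data (3) if and only if $\delta>0$ and $p\ge\frac{d+2}2$.*

*More precisely, suppose that*
$$
p<\tfrac{d+2}2\qquad\text{or}\qquad\delta=0. \tag{5}
$$
*For every $x_0\in\Omega$ and $\varepsilon>0$ there is a force $f$, supported in $[0,\varepsilon]\times B_\varepsilon(x_0)$ and with $\|f\|_{L^{p'}W^{-1,p'}}\le\varepsilon$, for which (1) has a continuum of Leray–Hopf solutions with $u_0=0$. One of them is smooth except at the point $(0,x_0)$. If $S$ is smooth, so is $f$ away from that point.*

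The case $\delta=0$ includes the Smagorinsky model without molecular viscosity.

**Theorem 2.** *Let $\Omega\subset\mathbb R^d$ be bounded, let $p\ge\frac{3d+2}{d+2}$, and assume (5). For every $u_0\in L^2_\sigma$, the forces for which (1) has a continuum of solutions satisfying the energy equality are dense in $L^{p'}(0,T_*;\mathcal V_p')$.*

**Theorem 3.** *Let $d=3$ and $11/5\le p<5/2$. The force in Theorem 1 can be chosen to lie in $N^{\sigma,p'}(0,T_*;\mathcal V_p')$ for all $0<\sigma<\sigma_*$. Thus the exponent $\sigma_*$ of [BKP] is also sharp.*

These results concern the deterministic forced problem. I do not treat $f=0$, forces in $L^1L^2$, or $d=2$.

### 1.4 The mechanism

An unstable eddy of size $r$ and lifetime $r^2$ has strain rate $r^{-2}$. It contributes $r^{d+2-2p}$ to $\iint|Du|^p$. Hence a sequence of such eddies with $r\to0$ fits in the energy class when $p<\frac{d+2}2$.

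For $p>2$, however, a perturbation of the eddy meets the very large viscosity $r^{-2(p-2)}$, which should suppress the instability. We avoid this by giving the eddy a microstructure. The eddy deforms on one set and perturbations can deform on the complementary set, where the viscosity stays of order one (Section 2).

Section 3 constructs an unstable eddy. Sections 4–6 pass a perturbation through infinitely many eddies of slowly increasing size, so that it grows from zero.

Deriving non-uniqueness from instability is the strategy of Jia and Šverák [JS], Vishik [Vi] and [ABC]. A cascade through swirls is used in [HQSZ]. Laminates with prescribed soft and stiff modes appear in work of Milton and Cherkaev [MC], and we realize laminates by oscillations in the usual way [MS]. Our instability is of Rayleigh's centrifugal type and is proved by classical commutator averaging.

## 2. Separating strain rates

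Let $\mathbb S$ be the space of traceless symmetric $d\times d$ matrices, with the Frobenius norm. Write $a\odot b=\frac12(a\otimes b+b\otimes a)$. For $\xi\ne0$ let
$$
\mathbb S_\xi=\{a\odot\xi:\ a\perp\xi\}.
$$
Let $\mathcal P\subset\mathbb S$ be the subspace of matrices supported in the upper left $2\times2$ block.

A *splitting* replaces a tuple $L\in\mathbb S^m$ by the two tuples $L\pm M$, where $M\in(\mathbb S_\xi)^m$ for a single $\xi$. A splitting may leave some entries unchanged. Finitely many successive splittings form a *tree* with root $L$.

**Lemma 4.** *Every $L\in\mathbb S^m$ is the root of a tree in which each leaf has at most one nonzero entry, and that entry does not belong to $\mathcal P$.*

*Proof.* Put $\mathbf 1=(1,\dots,1)$.

*(a) A tuple of commuting matrices can be split into tuples each lying in some $(\mathbb S_\xi)^m$.*

In a common orthonormal eigenbasis, $L=(\operatorname{diag}a^i)_i$ with $a^i\perp\mathbf 1$. Put $Y=(a^i\odot\mathbf 1)_i\in(\mathbb S_{\mathbf 1})^m$. Let $\mathsf R_j$ be conjugation by the reflection $e_j\mapsto-e_j$. The operator $\prod_j\frac12(I+\mathsf R_j)$ deletes off-diagonal entries, so it maps $Y$ to $L$.

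For any tuple $X$ we have $X-\mathsf R_jX\in(\mathbb S_{e_j})^m$. So $\frac12(I+\mathsf R_j)X$ splits into $X$ and $\mathsf R_jX$. Doing this for $j=1,\dots,d$ gives a tree whose leaves are reflected copies of $Y$.

*(b) Any pair $(X,Y)$ can be split into pairs with a zero entry.*

We use the following move. Suppose that $|e|=1$, $X\in\mathbb S_e$ and $Ye\cdot e=0$. Then $Y_e:=2(Ye)\odot e$ lies in $\mathbb S_e$, and $(X,Y)$ splits into
$$
(0,\,Y+Y_e)\quad\text{and}\quad(2X,\,Y-Y_e),\qquad\text{where }(Y-Y_e)e=0. \tag{6}
$$

By (a) applied to $X$ alone, we may assume that $X=c\,e_1\odot e_2$ in some orthonormal basis. Since $d\ge3$, there is $a\perp\mathbf 1$ with $a_1=-Y_{11}$ and $a_2=Y_{22}$. Split $Y$ into $Y\pm a\odot\mathbf 1$. One of these has zero $(1,1)$ entry and the other has zero $(2,2)$ entry. By symmetry we may assume $Y_{11}=0$. By (6) we may then assume $Ye_1=0$.

Now choose the orthonormal basis of $e_1^\perp$ anew, so that $Y$ has zero diagonal. This is possible by induction, because a traceless quadratic form has a nonzero null vector. We have $X=e_1\odot b$ with $b\perp e_1$. For $b',b''\perp e_1$, the matrix $e_1\odot(b'+b'')$ splits into $2e_1\odot b'$ and $2e_1\odot b''$. So we may assume $X=c\,e_1\odot e_j$ for some $j\ge2$.

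Apply (6) with $e=e_j$. Since $Ye_j\cdot e_1=0$, this preserves $Ye_1=0$. Thus we may assume $Ye_1=Ye_j=0$, and then $XY=YX=0$. By (a) we may assume that $X,Y\in\mathbb S_\xi$. Such a pair splits into $(2X,0)$ and $(0,2Y)$.

*(c) Conclusion.* If a tuple has two nonzero entries, apply (b) to them and leave the others fixed. This lowers the number of nonzero entries on every branch, so eventually at most one remains. If it lies in $\mathcal P$, it equals $a\odot b$ with orthogonal nonzero $a,b$ in the first coordinate plane. Split it into $(a\pm e_3)\odot b\notin\mathcal P$. ∎

**Lemma 5.** *There are a constant $C_d$ and a finite set $\mathcal X\subset\mathbb S\setminus\mathcal P$ with the following property. Let $B$ be a ball, let $\epsilon>0$, and let $V,\phi^1,\dots,\phi^n$ be smooth solenoidal fields of $(s,x)$, compactly supported in $[0,T]\times B$. Then there are a measurable partition $B=O_0\cup O_1\cup O_2$ with $|O_0|\le\epsilon$, and smooth solenoidal fields $\tilde V,\tilde\phi^i$, such that:*

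1. *For each $g\in\{V,\phi^1,\dots,\phi^n\}$ we have $\operatorname{supp}\tilde g\subset\operatorname{supp}g$ and, for $j=0,1,2$,*
$$|\partial_s^j(\tilde g-g)|\le\epsilon,\qquad|\partial_s^jD\tilde g|\le C_d|\partial_s^jDg|+\epsilon.$$
2. *On $[0,T]\times O_1$ we have $|D\tilde V|\le\epsilon$.*
3. *On $[0,T]\times O_2$ we have $|D\tilde\phi^i|\le\epsilon$ for all $i$, and $\operatorname{dist}(D\tilde V,\mathbb R\mathcal X)\le\epsilon$.*

*Proof.* Identify tuples with linear maps $\mathbb R^m\to\mathbb S$. Fix a tree with root $L$ and leaves $L_\ell$. Fix also finitely many smooth $\mathbb R^m$-valued functions $h$, compactly supported in $[0,T]\times B$.

We claim that there are disjoint sets $O^\ell$, filling $B$ up to measure $\epsilon$, and smooth solenoidal fields $z_h$ supported in $\operatorname{supp}h$, such that
$$
|\partial_s^jz_h|\le\epsilon,\qquad|\partial_s^jDz_h|\le C|\partial_s^jh|+\epsilon\quad(j\le2),\qquad|Lh+Dz_h-L_\ell h|\le\epsilon\ \text{ on }[0,T]\times O^\ell.
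$$
Here $C$ depends only on the tree.

We use induction on the depth; depth zero is trivial. Let the first splitting be $L\pm M$. Then $Mh=a\odot\xi$, where $|\xi|=1$ and $a\perp\xi$ depends linearly on $h$. Choose a smooth periodic function $\psi$ with $|\psi''|\le1$ and with $\psi''=\pm1$ on open intervals that fill all but a small fraction of the period. Set
$$
z^0_i=N^{-2}\sum_j\partial_j\big[\psi(N\xi\cdot x)(a_i\xi_j-a_j\xi_i)\big].
$$
This field is solenoidal. As $N\to\infty$ we have $z^0=O(N^{-1})$ and $Dz^0=\psi''(N\xi\cdot x)Mh+O(N^{-1})$, and the same holds after differentiation in $s$.

Fix $N$ large. Choose smooth spatial cutoffs $0\le\zeta_\pm\le1$, compactly supported in the interior of $B\cap\{\psi''(N\xi\cdot x)=\pm1\}$, so that the sets $\{\zeta_\pm=1\}$ almost fill $B$. Apply the induction hypothesis, with a smaller $\epsilon$, to the two subtrees and the functions $\zeta_\pm h$. Add the resulting fields to $z^0$, and intersect the resulting sets with $\{\zeta_\pm=1\}$. This proves the claim.

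Now take $\mathbb R^m=\mathbb S\times\mathbb S$, with a basis adapted to the product, and $L(X,Y)=X+Y$. Use the tree of Lemma 4, and let $\mathcal X$ be the set of nonzero entries of its leaves. Take $h=(DV,0)$ for $g=V$ and $h=(0,D\phi^i)$ for $g=\phi^i$, and put $\tilde g=g+z_h$.

Let $O_1$ be the union of the $O^\ell$ for which $L_\ell$ vanishes on the first factor. Every other $L_\ell$ vanishes on the second factor and has range in $\mathbb R\mathcal X$. The corresponding sets form $O_2$. ∎

## 3. An unstable eddy

Write $x'=(x_1,x_2,0,\dots,0)$, $Jx=(-x_2,x_1,0,\dots,0)$, $\varrho=|x'|$, $e_\varrho=x'/\varrho$ and $e_\vartheta=Jx/\varrho$. Fix $\kappa_*>-1$ and put
$$
E(x)=\sqrt2\,e_\varrho\odot e_\vartheta,\qquad\mathbb C(x)G=G+\kappa_*(E:G)E.
$$
Then $E\in\mathcal P$, $|E|=1$, and $\mathbb C$ is symmetric, bounded and uniformly positive. For a smooth solenoidal field $V$ with compact spatial support, consider on $\mathbb R^d$ the equation
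$$
\partial_sy+\operatorname{div}(2V\odot y-\mathbb CDy)+\nabla\pi=\operatorname{div}F,\qquad\operatorname{div}y=0. \tag{7}
$$
For $y(0)\in L^2_\sigma$ and $F\in L^2_{s,x}$, it is well posed in $C_sL^2\cap L^2_sH^1$.

**Lemma 6.** *There is such a $V$, $1$-periodic in $s$, for which the period map $\mathcal M$ of (7) with $F=0$ is a compact perturbation of a contraction on $L^2_\sigma$ and has spectral radius greater than $1$.*

*Proof.* Let $\mathcal A\ge0$ be the self-adjoint operator of the form $\int\mathbb CDy:Dy$. For every $V$, the operator $\mathcal M-e^{-\mathcal A}$ is compact. Indeed, if $y_n(0)\rightharpoonup0$, the Aubin–Lions lemma gives $V\odot y_n\to0$ in $L^2_{s,x}$. The energy estimate then gives $(\mathcal M-e^{-\mathcal A})y_n(0)\to0$.

Let $\mathcal H\subset L^2_\sigma$ consist of the fields equivariant under rotations of the first coordinate plane. Let $\mathcal H_0\subset\mathcal H$ consist of those that are also equivariant under reflections of that plane, that is, those with $y\cdot e_\vartheta=0$. Both spaces reduce $\mathcal A$.

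Let $\omega\in C_c^\infty$ be invariant under these rotations and reflections. Put $\omega_1=\omega$ and $\omega_2=\varrho^2\omega/2$. For $\Lambda\in2\pi\mathbb N$ set
$$
V=\sqrt\Lambda\,(\omega_1\cos\Lambda s+\omega_2\sin\Lambda s)\,Jx.
$$
On $\mathcal H$ we have $(Jx\cdot\nabla)y=Jy$. Hence (7) becomes $y'=-\mathcal Ay+\sqrt\Lambda\,\mathcal L(\Lambda s)y$, where
$$
\mathcal L(t)=\mathcal L_1\cos t+\mathcal L_2\sin t,\qquad\mathcal L_jy=-\mathbb P\big[2\omega_jJy+(y\cdot\nabla\omega_j)Jx\big],
$$
and $\mathbb P$ is the Leray projection. The operators $\mathcal L_j$ are bounded on $\mathcal H$, on $\mathcal H^1=\mathcal H\cap H^1$, and on the dual $\mathcal H^{-1}$.

For $y\in\mathcal H_0$ and an axisymmetric scalar $h$,
$$
\mathcal L_jy=-(2\omega_j\,y\cdot e_\varrho+\varrho\,y\cdot\nabla\omega_j)e_\vartheta,\qquad\mathcal L_j(he_\vartheta)=2\mathbb P(\omega_jhe_\varrho).
$$
Put $\mathcal N=\frac12(\mathcal L_2\mathcal L_1-\mathcal L_1\mathcal L_2)$. Since $\omega_1\nabla\omega_2-\omega_2\nabla\omega_1=\omega^2x'$, we obtain
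$$
\mathcal Ny=\mathbb P\big[\omega^2(x'\cdot y)x'\big]\qquad(y\in\mathcal H_0).
$$
So $-\mathcal A+\mathcal N$ preserves $\mathcal H_0$ and is self-adjoint there. Since $d\ge3$, there is $y_*\in\mathcal H_0\cap C_c^\infty$ with $x'\cdot y_*\not\equiv0$. Take $\omega$ equal to a large constant on its support. The quadratic form of $-\mathcal A+\mathcal N$ is then positive at $y_*$. Hence $e^{-\mathcal A+\mathcal N}$ has spectral radius greater than $1$.

Let $G_1(t)=\mathcal L_1\sin t-\mathcal L_2\cos t$. The mean of $\mathcal LG_1$ is $\mathcal N$, so there is a periodic $G_2$ with $G_2'=\mathcal LG_1-\mathcal N$. Substitute $y=\mathcal Qz$, where $\mathcal Q=I+\Lambda^{-1/2}G_1(\Lambda s)+\Lambda^{-1}G_2(\Lambda s)$. This gives
$$
\mathcal Qz'=-\mathcal A\mathcal Qz+(\mathcal N+\Lambda^{-1/2}\mathcal LG_2)z.
$$
Thus $z'=(-\mathcal A+\mathcal N)z$ up to an operator of norm $O(\Lambda^{-1/2})$ from $\mathcal H^1$ to $\mathcal H^{-1}$. By the energy estimate, $\mathcal M|_{\mathcal H}\to e^{-\mathcal A+\mathcal N}$ in operator norm as $\Lambda\to\infty$.

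The limit is therefore also a compact perturbation of $e^{-\mathcal A}$. So it has an isolated eigenvalue outside the closed unit disc. Such an eigenvalue persists for large $\Lambda$. ∎

Fix this $V$. We need the instability in a form that tolerates errors.

**Proposition 7.** *There are a nonzero bounded finite-rank projection $\Pi$ on $L^2(\mathbb R^d;\mathbb R^d)$ with range in $L^2_\sigma$, an integer $T\ge1$, and constants $K>1$ and $\eta>0$ with the following property. Let $y$ solve (7) on $[0,T]$, and put*
$$
\Xi=\Big(2+4\|DV\|_\infty\int_0^T\|y\|^2\,ds\Big)^{1/2}.
$$
*If $\|y(0)\|\le1$, $\|\Pi y(0)\|\ge1/K$ and $\|F\|_{L^2_{s,x}}\le\eta\,\Xi$, then*
$$
\|\Pi y(T)\|\ge\max\{4\|\Pi\|,\ 2\Xi/K\}.
$$

*Proof.* Choose $1<b_1<b_2$ so that $\mathcal M$ has no spectrum in $\{b_1\le|z|\le b_2\}$ and some spectrum in $\{|z|>b_2\}$. Let $\Pi$ be the Riesz projection onto the latter part, composed with $\mathbb P$. It is real and of finite rank.

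Let $y^0$ solve (7) with $F=0$ and $y^0(0)=y(0)$. Put $P=\|\Pi y^0(T)\|$. With constants independent of $T$ and $K$,
$$
P\ge c\,b_2^T/K,\qquad\|y^0(s)\|\le C(b_2^{s-T}P+b_1^s)\quad(0\le s\le T).
$$
Hence there is $C_0\ge1$, independent of $T$ and $K$, such that
$$
2+8\|DV\|_\infty\int_0^T\|y^0\|^2\le C_0^2P^2\qquad\text{whenever }P\ge b_1^T.
$$
Set $K=8C_0$. Then choose $T$ with $c\,b_2^T/K\ge\max\{b_1^T,8\|\Pi\|\}$.

The energy estimate gives $\sup_s\|y-y^0\|\le C_T\eta\Xi$. Therefore $\Xi^2\le C_0^2P^2+C_T'\eta^2\Xi^2$. For small $\eta$ we get $\Xi\le2C_0P$, and then $\|\Pi y(T)\|\ge P/2$. Both claimed bounds follow. ∎

## 4. The reference flow and the force

From now on assume $p>\frac{2d}{d+2}$ and (5), and take $x_0=0$. The index $k$ is always a large integer.

### 4.1 Scales

Put $r_k=e^{-\sqrt k}$. Then $r_{k-1}/r_k\to1$. Moreover, for all $c,C>0$,
$$
\sum_kk^Cr_k^c<\infty,\qquad2^{-k}r_k^{-C}\to0.
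$$
We choose a background strain rate $\alpha_k$ as in the table, and set
$$
\tau_k=r_k^2/\mu(\alpha_k),\qquad\beta_k=\alpha_k\tau_k,\qquad\kappa_*=\lim_k\kappa(\alpha_k).
$$

| Case | Range | $\alpha_k$ | Order of $\tau_k$ | $\kappa_*$ |
|---|---|---|---|---|
| A | $2<p<\frac{d+2}2$ | $1$ | $r_k^2$ | $\kappa(1)$ |
| B | $p\ge\frac{d+2}2$, $\delta=0$ | $r_k^{(2-1/p)/(p-2)}$ | $r_k^{1/p}$ | $\kappa(0)$ |
| C | $p\le2$ | $c_*r_k^{-2/(3-p)}$ | $r_k^{2/(3-p)}$ | $\kappa(\infty)$ |

Take $V,\Pi,T,K,\eta$ from Section 3 for this $\kappa_*$. In cases A and B we have $\beta_k\to0$. In case C we have $\beta_k\asymp c_*^{3-p}$, and we fix $c_*>0$ small. In all cases $\delta_k:=\delta/\alpha_k$ is bounded and, for some $c>0$,
$$
\beta_k\le\frac1{16T},\qquad\frac{r_k^2}{\tau_k^2}\le C\tau_k^{1-p},\qquad\tau_k^{1-p}r_k^d\le Cr_k^c. \tag{8}
$$
In case A the last inequality is exactly the condition $p<\frac{d+2}2$.

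### 4.2 One stage

A number $\theta\in(0,\frac12)$ and numbers $\epsilon_k\in(0,1)$ will be chosen in Section 5. Constants $C$ may depend on $\theta$, but not on $k$ or $\epsilon_k$. Put $Q_k=(0,T)\times B_k$, where $B_k$ is the ball of radius $k$.

**Time cutoffs.** Choose smooth $1$-periodic functions $\chi$ and $\zeta$, supported in $(0,\theta)+\mathbb Z$, such that $\int_0^1\chi=1$, $0\le\zeta\le1$, and $\zeta=1$ on $\operatorname{supp}\chi$. Write
$$
\chi_k(s)=\chi(ks),\qquad\zeta_k(s)=\zeta(ks),\qquad J_k=\{s\in(0,T):ks\in(0,\theta)+\mathbb Z\}.
$$

**Microstructure.** Fix a sequence $\mathcal D$ of smooth solenoidal fields with compact support in $[0,T]\times\mathbb R^d$. For each integer $R$, we require that $\mathcal D$ contain a $C^1$-dense subset of the fields supported in $[0,T]\times B_R$, and also of the time-independent ones.

Apply Lemma 5, with $B=B_k$ and $\epsilon=\epsilon_k$, to $V$ and to those of the first $k$ members $\phi$ of $\mathcal D$ that are supported in $[0,T]\times B_k$. Call the resulting fields $\tilde V_k$ and $\tilde\phi_k$, and the sets $O^k_0,O^k_1,O^k_2$.

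**Background.** There is a solenoidal $Z_k\in C_c^\infty(Q_k)$ such that
$$
|\partial_s^jZ_k|\le\epsilon_k\ \ (j\le2),\qquad|DZ_k|\le2,\qquad\int_0^T\|\partial_sDZ_k\|_\infty\le4,
$$
and such that $\min_\pm|DZ_k\mp E|\le\epsilon_k$ on $Q_k$ outside an exceptional set of measure at most $\epsilon_k$. Indeed, with $\psi$ as in the proof of Lemma 5, take
$$
Z_k=\sqrt2\,N^{-1}g_0(s)g_1(x)\psi'(N\varrho)\,e_\vartheta.
$$
Here $g_0\in C_c^\infty(0,T)$ has total variation $2$, and $g_1\in C_c^\infty(B_k\setminus\{\varrho=0\})$ is axisymmetric. Both take values in $[0,1]$ and equal $1$ outside small sets. Then $DZ_k=g_0\big(g_1\psi''(N\varrho)E+O(N^{-1})\big)$, and it suffices to take $N$ large.

Now set $V_k=\chi_k\tilde V_k+\beta_kZ_k\in C_c^\infty(Q_k)$. It satisfies
$$
|\partial_s^jV_k|\le Ck^j\ \ (j\le2),\qquad|DV_k|\le C,\qquad\int_0^T\|\partial_sDV_k\|_\infty\le Ck. \tag{9}
$$

### 4.3 The force

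Put $t_k=T\sum_{j>k}\tau_j$ and $I_k=[t_k,t_{k-1}]$. Thus $t_k\downarrow0$, and stage $k$ is followed by stage $k-1$. Define
$$
U_k(t,x)=\frac{r_k}{\tau_k}V_k\Big(\frac{t-t_k}{\tau_k},\frac x{r_k}\Big),\qquad U=v+\sum_{k>k_0}U_k.
$$
Here $v$ is a fixed smooth solenoidal field, compactly supported in $[0,T_*]\times(\Omega\setminus\{0\})$. For Theorems 1 and 3 we take $v=0$. For large $k_0$ the summands have disjoint supports in $[0,T_*]\times\Omega$.

Let $\mathcal F(u)=\partial_tu+\operatorname{div}(u\otimes u-S(Du))$. Our force is
$$
f=\mathcal F(U)=\mathcal F(v)+\sum_{k>k_0}f_k,\qquad f_k=\mathcal F(U_k).
$$
By (8) and (9), $|U_k|^2+|S(DU_k)|\le C\tau_k^{1-p}$. The field $\partial_tU_k$ has mean zero, is supported in $B_{kr_k}$, and is bounded by $Ckr_k\tau_k^{-2}$. Poincaré's inequality therefore gives
$$
\|f_k(t)\|_{W^{-1,p'}}\le F_k:=Ck^2\tau_k^{1-p}(kr_k)^{d/p'}.
$$
Consequently
$$
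\|f_k\|_{L^{p'}W^{-1,p'}}^{p'}+\|DU_k\|_{L^p_{t,x}}^p+\sup_t\|U_k(t)\|^2\le Ck^C\tau_k^{1-p}r_k^d\le Ck^Cr_k^c. \tag{10}
$$
The right side is summable. So $U$ is a Leray–Hopf solution with datum $v(0)$ and force $f$, and it is smooth away from $(0,0)$. As $k_0\to\infty$, the difference $f-\mathcal F(v)$ tends to zero in $L^{p'}W^{-1,p'}$ and its support shrinks to $(0,0)$.

## 5. Each stage amplifies perturbations

Let $q=\max\{p,\frac{d+2}2\}$ and $\Psi(G)=(1+|G|)^{q-2}G$. For $0<\lambda\le1$, consider the regularized equation for $w=u-U$:
$$
\partial_tw+\operatorname{div}\big(2U\odot w+w\otimes w-S(DU+Dw)+S(DU)-\lambda\Psi(Dw)\big)+\nabla\pi=0,\qquad\operatorname{div}w=0. \tag{11}
$$
Away from $t=0$ the field $U$ is smooth. There the classical monotonicity method [La, Li] gives a solution in $C_tL^2_\sigma\cap L^q_t\mathcal V_q$ for every datum in $L^2_\sigma$. The difference $z$ of two solutions $w_1,w_2$ satisfies, by (2) and interpolation,
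$$
\frac12\frac d{dt}\|z\|^2+c\lambda\|\nabla z\|^2\le\|D(U+w_1)\|_q\|z\|_{2q'}^2\le c\lambda\|\nabla z\|^2+C_\lambda\|D(U+w_1)\|_q^{\frac{2q}{2q-d}}\|z\|^2. \tag{12}
$$
Since $\frac{2q}{2q-d}\le q$, the solution is unique and depends continuously on its datum. It satisfies
$$
\frac12\frac d{dt}\|w\|^2+\int\big(S(DU+Dw)-S(DU)+\lambda\Psi(Dw)\big):Dw=-\int DU:w\otimes w. \tag{13}
$$
By (9) and Gronwall's lemma there is $\Gamma\ge2$, independent of $k$, $\epsilon_k$ and $\lambda$, such that
$$
\|w(t)\|\le\Gamma\|w(t_k)\|\qquad(t\in I_k). \tag{14}
$$

Extend $w$ by zero outside $\Omega$, identifying the torus with a cube centred at $0$. Define
$$
P_k(w)=\big\|\Pi\big[r_k^{d/2}w(t_k,r_k\,\cdot)\big]\big\|.
$$

**Lemma 8.** *The numbers $\theta$ and $\epsilon_k\to0$ can be chosen so that the following holds for all large $k$. Let $w$ solve (11) on $I_k$ with $0<\lambda\le\epsilon_k$, and suppose that*
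$$
e^{-k^2}\le\|w(t_k)\|\le KP_k(w)\le K2^{-k}. \tag{15}
$$
*Then $\|w(t_{k-1})\|\le KP_{k-1}(w)$ and $P_{k-1}(w)\ge3P_k(w)$.*

*Proof.* We fix $\theta$ so that $C_1\sqrt\theta\le\eta$. Here $C_1$ is the constant of Step 4, which depends only on $d$ and $\kappa_*$.

**Step 1: rescaling and the choice of $\epsilon_k$.** Put
$$
a_k=\|w(t_k)\|,\qquad y_k(s,x)=a_k^{-1}r_k^{d/2}w(t_k+\tau_ks,r_kx),\qquad\gamma_k=\frac{a_k}{\alpha_kr_k^{1+d/2}}.
$$
Then $\|y_k(0)\|=1$, and $\gamma_k\to0$ by (15). Define
$$
A_k(s,x)=\alpha_k^{-1}(DU)(t_k+\tau_ks,r_kx),\qquad S_k(X)=\frac{S(\alpha_kX)}{\alpha_k\mu(\alpha_k)},
$$
$$
\Sigma_k=\frac{S_k(A_k+\gamma_kDy_k)-S_k(A_k)}{\gamma_k},\qquad\Sigma_k^\lambda=\frac{\lambda\Psi(\alpha_k\gamma_kDy_k)}{\alpha_k\gamma_k\mu(\alpha_k)}.
$$
On $Q_k$ we have $A_k=DZ_k+\beta_k^{-1}\chi_kD\tilde V_k$, and (11) becomes
$$
\partial_sy_k+\operatorname{div}\big(2V_k\odot y_k+\beta_k\gamma_k\,y_k\otimes y_k-\Sigma_k-\Sigma_k^\lambda\big)+\nabla\pi_k=0. \tag{16}
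$$
By (2), uniformly in $k$,
$$
\Sigma_k:Dy_k\asymp|\Sigma_k||Dy_k|\asymp(\delta_k+|A_k|+\gamma_k|Dy_k|)^{p-2}|Dy_k|^2. \tag{17}
$$

Let
$$
\mathcal E_k=\sup_{0\le s\le T}\Big(\|y_k(s)\|^2+2\int_0^s\!\!\int(\Sigma_k+\Sigma_k^\lambda):Dy_k\Big),
$$
where the spatial integral is over the whole rescaled domain. By (13) and (14), $\mathcal E_k\le C$. For large $k$ we also have $\beta_k\|DZ_k\|_\infty+\tau_k\|Dv\|_\infty\le\frac1{4T}$. The corresponding terms in (13) contribute at most $\mathcal E_k/2$, so
$$
\mathcal E_k\le2+4\sup_{0\le s\le T}\Big|\int_0^s\!\!\int\chi_kD\tilde V_k:y_k\otimes y_k\Big|. \tag{18}
$$

For fixed $k$, (15) confines $\gamma_k$ to a compact subset of $(0,\infty)$, and $|A_k|\le C/\beta_k$. Hence (17) and $\mathcal E_k\le C$ give a constant $M_k\ge1$, *independent of $\epsilon_k$, $\lambda$ and $w$*, such that
$$
\|Dy_k\|_{L^p(Q_k)}+\|\Sigma_k\|_{L^{p'}(Q_k)}+\|\Sigma_k\|_{L^1(Q_k)}\le M_k,\qquad\|\Sigma_k^\lambda\|_{L^1(Q_k)}\le M_k\lambda^{1/q}. \tag{19}
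$$
We choose
$$
\epsilon_k=\beta_k(kM_k)^{-k}.
$$
Then $k\epsilon_k/\beta_k\to0$, and $M_k\epsilon_k^c\to0$ for every $c>0$.

Suppose now that the conclusion fails for solutions along a sequence $k\to\infty$. We pass to subsequences freely.

**Step 2: local bounds.** Partition $Q_k$ into three sets:

- The *bad set* $\mathcal B_k$ is the union of $(0,T)\times O_0^k$ and the exceptional set of $Z_k$. Its measure is at most $(T+1)\epsilon_k$.
- The *stiff set* is $\mathcal K_k=(\{\chi_k\ne0\}\times O_2^k)\setminus\mathcal B_k$.
- The *soft set* $\mathcal G_k$ is the remainder.

By Lemma 5, uniformly,
$$
A_k=\pm E+o(1)\ \text{ on }\mathcal G_k,\qquad A_k\in\pm E+\mathbb R\mathcal X+o(1)\ \text{ on }\mathcal K_k. \tag{20}
$$
The unit sphere of $\mathcal P$ has positive distance from $\mathbb R\mathcal X$. So $|A_k|\ge c>0$ on $Q_k\setminus\mathcal B_k$.

If $p>2$, then (17) bounds $Dy_k$ in $L^2(Q_k\setminus\mathcal B_k)$, and (19) gives $\int_{\mathcal B_k}|Dy_k|^2\le M_k^2|\mathcal B_k|^{1-2/p}\to0$.

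If $p\le2$, then $\beta_k\asymp1$, so $|A_k|\le C$. In this case (17) bounds $(1+|Dy_k|)^{p-2}|Dy_k|^2$ in $L^1(Q_k)$.

Put $p_0=\min\{p,2\}$. In both cases Korn's inequality shows that
$$
y_k\ \text{ is bounded in }L^{p_0}(0,T;W^{1,p_0}(B_R))\ \text{ for every }R. \tag{21}
$$

**Step 3: linearization.** Let
$$
\mathcal G_k'=\mathcal G_k\cap\{|Dy_k|\le\gamma_k^{-1/2}\},\qquad H_k=\mathbf 1_{\mathcal G_k'}Dy_k.
$$
We have
$$
S_k'(X)=\frac{\mu(\alpha_k|X|)}{\mu(\alpha_k)}\big(I+\kappa(\alpha_k|X|)\hat X\otimes\hat X\big).
$$
Since $\kappa$ is bounded, the prefactor tends to $1$ as $|X|\to1$, uniformly in $k$. Thus $S_k'(X)=\mathbb C+o(1)$ when $X=\pm E+o(1)$. By (20),
$$
\Sigma_k=\mathbb CH_k+o(1)|H_k|\qquad\text{uniformly on }\mathcal G_k'.
$$
It follows that
$$
\limsup\|H_k\|_{L^2_{s,x}}^2\le C(\kappa_*)\limsup\mathcal E_k. \tag{22}
$$
By (17) and (19), we also have
$$
\int_{\mathcal G_k\setminus\mathcal G_k'}|\Sigma_k|\le C\gamma_k^{1/2}\mathcal E_k\to0,\qquad\int_{\mathcal B_k}|\Sigma_k|\le M_k|\mathcal B_k|^{1/p}\to0,\qquad\int_{Q_k}|\Sigma_k^\lambda|\to0.
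$$

The stress on the stiff set may be very large. We remove it by the choice of test function. For $\phi\in\mathcal D$ put
$$
\phi_k=\phi+\zeta_k(\tilde\phi_k-\phi).
$$
This field is solenoidal and supported in $\operatorname{supp}\phi$. It equals $\phi$ for $s\notin J_k$. Both $\phi_k-\phi$ and $\partial_s(\phi_k-\phi)$ tend to zero uniformly. Moreover,
$$
|D\phi_k|\le(C_d+1)|D\phi|+\epsilon_k\ \text{ everywhere},\qquad|D\phi_k|\le\epsilon_k\ \text{ on }\mathcal K_k. \tag{23}
$$
Hence $\int_{\mathcal K_k}|\Sigma_k||D\phi_k|\le M_k\epsilon_k\to0$. Testing (16) with $\phi_k$ therefore gives, uniformly in $0\le s_1\le s_2\le T$,
$$
\big[\langle y_k,\phi\rangle\big]_{s_1}^{s_2}=\int_{s_1}^{s_2}\!\!\int\Big(y_k\cdot\partial_s\phi+(2\chi_kV\odot y_k-\mathbb CH_k):D\phi_k\Big)+o(1). \tag{24}
$$

**Step 4: the limit.** For time-independent $\phi\in\mathcal D$, the right side of (24) is $O(|s_2-s_1|^{1/2})+o(1)$. So there is a solenoidal field $y$ such that $y_k(s)\rightharpoonup y(s)$ in $L^2(\mathbb R^d)$ for every $s\in[0,T]$.

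Since $p_0>\frac{2d}{d+2}$, the embedding $W^{1,p_0}(B_R)\subset L^2(B_R)$ is compact. By (21), Ehrling's lemma and the $L^\infty L^2$ bound,
$$
y_k\to y\quad\text{in }L^2((0,T)\times B_R)\ \text{ for every }R.
$$

The fields $\chi_k\tilde V_k$ and $\chi_k\phi_k$ converge to $V$ and $\phi$ as distributions. Their symmetric gradients are uniformly bounded and supported in fixed compact sets. Thus $\chi_kD\tilde V_k\to DV$ and $\chi_kD\phi_k\to D\phi$ weakly-$*$ in $L^\infty$. The integrals in (18) are equi-Lipschitz in $s$, so they converge uniformly. Therefore
$$
\limsup\mathcal E_k\le2+4\|DV\|_\infty\int_0^T\|y\|^2=\Xi^2. \tag{25}
$$

For $s\notin J_k$ there is no stiff set. At those times $H_k$ and $Dy_k$ differ, within $B_R$, only on a space-time set whose measure tends to zero. By (21), $\mathbf 1_{J_k^c}(H_k-Dy_k)\to0$ in $L^1_{\rm loc}$. Also $\mathbf 1_{J_k^c}y_k\rightharpoonup(1-\theta)y$. Hence
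$$
\mathbf 1_{J_k^c}H_k\rightharpoonup(1-\theta)Dy\qquad\text{in }L^2((0,T)\times\mathbb R^d).
$$
By (22) and (25), $y\in L^2_sH^1$ and $\|Dy\|_{L^2_{s,x}}\le C(\kappa_*)\Xi$.

Passing to the limit in (24), we obtain
$$
\big[\langle y,\phi\rangle\big]_0^T-\iint\Big(y\cdot\partial_s\phi+(2V\odot y-\mathbb CDy):D\phi\Big)=\theta\iint\mathbb CDy:D\phi-\lim_k\int_{J_k}\!\int\mathbb CH_k:D\phi_k.
$$
By (23),
$$
\limsup\|\mathbf 1_{J_k}D\phi_k\|_{L^2_{s,x}}\le(C_d+1)\sqrt\theta\,\|D\phi\|_{L^2_{s,x}}.
$$
So the right side of the limit identity is at most $C_1\sqrt\theta\,\Xi\|D\phi\|_{L^2_{s,x}}$ in absolute value, with $C_1=C_1(d,\kappa_*)$. By density and the Riesz representation theorem, $y$ solves (7) with $\|F\|_{L^2_{s,x}}\le C_1\sqrt\theta\,\Xi\le\eta\,\Xi$.

**Step 5: conclusion.** We have $\|y(0)\|\le1$. Since $\Pi$ has finite rank, (15) gives $\|\Pi y(0)\|\ge1/K$. So Proposition 7 applies.

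Let $\rho_k=r_{k-1}/r_k$. Since $\rho_k\to1$, we have $\rho_k^{d/2}y_k(T,\rho_k\,\cdot)\rightharpoonup y(T)$. Hence
$$
P_{k-1}(w)/a_k\to\|\Pi y(T)\|\ge\max\{4\|\Pi\|,\,2\Xi/K\}.
$$
On the other hand, $P_k(w)\le\|\Pi\|a_k$, and (25) gives $\|w(t_{k-1})\|\le(\Xi+o(1))a_k$. Both conclusions of the lemma therefore hold for large $k$ along our sequence. This is a contradiction. ∎

## 6. Proofs of the theorems

### 6.1 Approximate solutions

Fix $k_0$ large. Since $K>1$, approximating a nonzero element of the range of $\Pi$ gives a solenoidal $\phi_*\in C_c^\infty(\mathbb R^d)$ with $0<\|\phi_*\|\le K\|\Pi\phi_*\|$.

Fix $b\in[\frac12,1]$ and a large $N>k_0$. Solve (11) on $[t_N,T_*]$ with
$$
\lambda=\lambda_N:=\min_{k_0<k\le N}\epsilon_k,\qquad w(t_N)=a\,\phi_*(\cdot/r_N),\quad a\ge0.
$$
The function
$$
m(a)=\max_{k_0\le k\le N}2^kP_k(w)
$$
is continuous, vanishes at $a=0$, and tends to infinity with $a$. Choose $a$ with $m(a)=b$. Call the solution $w^N$, and let $j$ be an index at which the maximum is attained.

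For $j\le k\le N$, (14) gives
$$
\|w^N(t_k)\|\ge\Gamma^{-(k-j)}\frac{b\,2^{-j}}{\|\Pi\|}\ge\frac{\Gamma^{-k}}{2\|\Pi\|}\ge e^{-k^2}.
$$
Also $P_k(w^N)\le2^{-k}$ for $k_0\le k\le N$, and $\|w^N(t_N)\|\le KP_N(w^N)$. By Lemma 8 and downward induction, (15) holds for $j\le k\le N$.

If $j>k_0$, Lemma 8 would give $2^{j-1}P_{j-1}(w^N)\ge\frac32b$, contradicting $m(a)=b$. Hence $j=k_0$. We conclude that
$$
P_{k_0}(w^N)=b\,2^{-k_0},\qquad\|w^N(t)\|\le\Gamma K2^{-k}\quad(t\in I_k,\ k_0<k\le N). \tag{26}
$$

### 6.2 Proof of Theorem 1

After time $t_{k_0}$ we have $U=v$. By (13) and (26), both $\sup_t\|w^N(t)\|$ and the total dissipation in (13) on $[t_N,T_*]$ are bounded independently of $N$. From (2),
$$
|G|^p\le C\big(S(A+G)-S(A)\big):G+C(\delta+|A|)^p.
$$
Together with (10), this bounds $w^N$ in $L^p(t_N,T_*;\mathcal V_p)$ uniformly in $N$. Also $\lambda_N\Psi(Dw^N)\to0$ in $L^{q'}$.

The field $u^N=U+w^N$ solves (1) with force $f+\lambda_N\operatorname{div}\Psi(Dw^N)$. By the Aubin–Lions lemma and a diagonal argument, a subsequence converges to a field $u$ on every interval $[t_k,T_*]$. The convergence holds in $C_wL^2$, weakly in $L^p\mathcal V_p$, and strongly in $L^{2\ell}_{t,x}$ for some $\ell>1$. Here we use the bound in $L^{p(d+2)/d}_{t,x}$ and the inequality $p(d+2)/d>2$.

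The weak limit of $S(Du^N)$ is $S(Du)$. For $p\ge\frac{3d+2}{d+2}$ this is Minty's argument: the limit equation can be tested with $u$, starting from almost any positive time. For smaller $p$ we use the compactness result at the core of [DRW], proved by Lipschitz truncation. A pressure-free treatment, written for $d=3$, is in [BDS, Theorem 2.16 and Section 3].

> Let $p>\frac{2d}{d+2}$. On a space-time cylinder, let solenoidal fields $u^N$ be bounded in $L^\infty L^2\cap L^pW^{1,p}$ and converge to $u$ in $L^2$. Suppose that $\partial_tu^N=\operatorname{div}(S(Du^N)+F^N)$ against solenoidal test fields, where $F^N$ converges strongly in $L^\ell$ for some $\ell>1$. Then $S(Du^N)\rightharpoonup S(Du)$.

This applies on every cylinder compactly contained in $(0,T_*)\times\Omega$, where $f$ is the divergence of a bounded tensor. So $u$ solves (1) for $t>0$.

Next, test the equation for $u^N$ with $u^N$ on $[s,t]$, where $s>0$. The regularizing term satisfies
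$$
\lambda_N\iint\Psi(Dw^N):Du^N\ge\lambda_N\iint\Psi(Dw^N):DU\to0.
$$
Monotonicity gives $\liminf\iint S(Du^N):Du^N\ge\iint S(Du):Du$. Along a subsequence, $u^N(s)\to u(s)$ in $L^2$ for almost every $s$. Hence (4) holds for almost every $s>0$ and all $t\ge s$.

By (10) and (26), $u(t)\to v(0)$ in $L^2$ as $t\downarrow0$. Thus the weak formulation and (4) extend to $s=0$. So $u$ is a Leray–Hopf solution with datum $v(0)$ and force $f$.

Finally, $P_{k_0}(u-U)=b\,2^{-k_0}$, because $\Pi$ has finite rank. The force does not depend on $b$, and different $b\in[\frac12,1]$ give different solutions. With $v=0$ and $k_0$ large, this proves the non-uniqueness statement.

If $\delta>0$ and $p\ge\frac{d+2}2$, uniqueness is the classical estimate (12) with $q=p$. The coercivity on its left side is then supplied by (2). ∎

### 6.3 Proof of Theorem 2

Let $\mathcal W=\{u\in L^p\mathcal V_p:\partial_tu\in L^{p'}\mathcal V_p'\}$. For $p\ge\frac{3d+2}{d+2}$, this space embeds in $C_tL^2\cap L^{2p'}_{t,x}$. Hence $\mathcal F:\mathcal W\to L^{p'}\mathcal V_p'$ is continuous.

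Given data $(u_0,f_0)$, let $u\in\mathcal W$ be a solution. Approximate it in $\mathcal W$ by a smooth solenoidal field $v$, compactly supported in $[0,T_*]\times\Omega$. Fix a smooth function $g(t)$ with $g(0)=0$ and $g=1$ on $[T_*/2,T_*]$. Put $\bar u=u+g(v-u)$. Then $\bar u(0)=u_0$, and $\mathcal F(\bar u)$ is as close to $f_0$ as we wish.

On $[T_*/2,T_*]$ we have $\bar u=v$. Apply the construction above on this interval, around a point of $\Omega$ outside the spatial support of $v$. After an arbitrarily small further change of the force, this gives a continuum of continuations of $\bar u|_{[0,T_*/2]}$. All of them belong to $\mathcal W$, so they satisfy the energy equality. ∎

### 6.4 Proof of Theorem 3

We are in case A with $d=3$ and $v=0$. Since $p>2$, we have $|\partial_tS(DU_k)|\le C\tau_k^{2-p}|\partial_tDU_k|$. By (9), the total variation of $t\mapsto f_k(t)\in W^{-1,p'}$ is therefore at most $CkF_k$. Recall that $f_k$ is bounded by $F_k$ and supported in $I_k$. For $0<\sigma p'\le1$ and $h>0$ it follows that
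$$
\int\|f_k(t+h)-f_k(t)\|_{W^{-1,p'}}^{p'}\,dt\le CF_k^{p'}\min\{\tau_k,kh\}\le Ck^C\,\tau_k^{\frac52-p-\sigma p'}\,h^{\sigma p'}.
$$
The $p'$-th roots are summable in $k$ when $\sigma p'<\frac52-p$. This is the condition $\sigma<\sigma_*$. ∎

## References

- **[ABC]** D. Albritton, E. Brué, M. Colombo, *Non-uniqueness of Leray solutions of the forced Navier–Stokes equations*, Ann. of Math. 196 (2022); *Gluing non-unique Navier–Stokes solutions*, Ann. PDE 9 (2023).
- **[Be]** S. E. Berkemeier, *Existence and non-uniqueness of ergodic Leray–Hopf solutions to the stochastic power-law flows*, arXiv:2412.08622.
- **[BDS]** D. Breit, L. Diening, S. Schwarzacher, *Solenoidal Lipschitz truncation for parabolic PDEs*, Math. Models Methods Appl. Sci. 23 (2013). Numbering as in arXiv:1209.6522.
- **[BKP]** M. Bulíček, P. Kaplický, D. Pražák, *Time regularity of flows of non-Newtonian fluids with critical power-law growth*, arXiv:1802.10053.
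- **[BMS]** J. Burczak, S. Modena, L. Székelyhidi Jr., *Non uniqueness of power-law flows*, Comm. Math. Phys. 388 (2021).
- **[DRW]** L. Diening, M. Růžička, J. Wolf, *Existence of weak solutions for unsteady motions of generalized Newtonian fluids*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 9 (2010).
- **[HQSZ]** T. Y. Hou, X. Qin, P. Song, W. Zhang, *A viscous cascade construction of nonunique Leray–Hopf solutions to the unforced 3D Navier–Stokes equations*, arXiv:2611.06117.
- **[HWY]** T. Y. Hou, Y. Wang, C. Yang, *Nonuniqueness of Leray–Hopf solutions to the unforced incompressible 3D Navier–Stokes equation*, arXiv:2509.25116.
- **[JS]** H. Jia, V. Šverák, *Are the incompressible 3d Navier–Stokes equations locally ill-posed in the natural energy space?*, J. Funct. Anal. 268 (2015).
- **[KMS]** C. Khor, C. Miao, X. Su, *Nonuniqueness of Leray–Hopf solutions to the forced fractional Navier–Stokes equations in three dimensions, up to the J. L. Lions exponent*, arXiv:2306.06358.
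- **[La]** O. A. Ladyzhenskaya, *The Mathematical Theory of Viscous Incompressible Flow*, 2nd ed., Gordon and Breach, 1969.
- **[Li]** J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.
- **[MC]** G. W. Milton, A. V. Cherkaev, *Which elasticity tensors are realizable?*, J. Eng. Mater. Technol. 117 (1995).
- **[MNRR]** J. Málek, J. Nečas, M. Rokyta, M. Růžička, *Weak and Measure-valued Solutions to Evolutionary PDEs*, Chapman & Hall, 1996.
- **[MS]** S. Müller, V. Šverák, *Convex integration for Lipschitz mappings and counterexamples to regularity*, Ann. of Math. 157 (2003).
- **[Vi]** M. Vishik, *Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II*, arXiv:1805.09426 and arXiv:1805.09440.
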